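\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title[Helical Navier-Stokes flows with measure vorticity]{Global well-posedness of the 3D Navier-Stokes equations with helical symmetry and a measure as initial vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the three-dimensional Navier-Stokes equations in the whole space, for helically symmetric initial vorticities which are measures of finite mass per period. We prove that each such measure generates exactly one global helical solution. There is no restriction on the size, sign or swirl of the data, which may contain infinitely many vortex filaments and vortex sheets. The solution satisfies scale invariant bounds, is a Lipschitz function of the data uniformly in time, and converges to a Lamb-Oseen vortex. The a priori estimates rest on the decomposition of helical vector fields introduced by Jiu, Lopes Filho, Niu and Nussenzveig Lopes.
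\end{abstract}

\maketitle

\section{Introduction}

The motion of a viscous incompressible fluid filling $\R^3$, with prescribed initial vorticity $\mu$, is governed by
\begin{equation}\label{NS}
\left\{
\begin{array}{ll}
\partial_t u+u\cdot\nabla u+\nabla p=\Delta u, & (x,t)\in\R^3\times(0,\infty),\\[1mm]
\dv u=0, & (x,t)\in\R^3\times(0,\infty),\\[1mm]
\curl u|_{t=0}=\mu . &
\end{array}
\right.
\end{equation}
Here $u$ is the velocity, $p$ is the pressure, and the viscosity has been normalized to one. The vorticity $\omega=\curl u$ satisfies
\begin{equation}\label{vort}
\partial_t\omega+u\cdot\nabla\omega-\Delta\omega=\omega\cdot\nabla u .
\end{equation}
Vortex sheets and vortex filaments are described by measures $\mu$ carried by surfaces and curves. Filaments are critical for the scaling $u\mapsto\lambda u(\lambda x,\lambda^2t)$, so a filament of large circulation is not a perturbation of the heat flow, however short the time interval.

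For planar flows the stretching term $\omega\cdot\nabla u$ vanishes and the theory is complete. Existence for every finite measure is due to Cottet \cite{Co} and to Giga, Miyakawa and Osada \cite{GMO}. Gallay and Wayne \cite{GW} proved uniqueness for a Dirac mass, see also \cite{GGL}, and showed that the Lamb-Oseen vortices describe the large time behavior. Uniqueness for all finite measures is the theorem of Gallagher and Gallay \cite{GG}; another proof is in \cite{BM}.

In three dimensions, Giga and Miyakawa \cite{GM} solved \eqref{NS} globally when the Morrey norm
\begin{equation}\label{morrey}
\sup_{x\in\R^3,\ \rho>0}\rho^{-1}|\mu|(B(x,\rho))
\end{equation}
is small. Bedrossian, Germain and Harrop-Griffiths \cite{BGH} constructed local solutions from a smooth closed filament of arbitrary circulation. For axisymmetric flows without swirl, where stretching can be removed by a change of unknown, global results with large filaments were obtained in \cite{FS,GS,LL}.

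Helical flows are those invariant under a one-parameter group of screw motions. Their vortex stretching is a genuine one. Even if the \emph{helical swirl} $\eta=u\cdot\xi$, where $\xi=(x_2,-x_1,1)$, vanishes initially, viscosity creates it at once. Global regularity for data of finite energy goes back to Mahalov, Titi and Leibovich \cite{MTL}; see \cite{JLNN} for the whole space. Three recent papers treat infinite energy.
\begin{itemize}
\item Gancedo and Hidalgo-Torn\'e \cite{GH1} built a global solution from a single helical filament. Its uniqueness near $t=0$ is proved among solutions which are assumed to have a Lamb-Oseen structure near the filament.
\item The same authors \cite{GH2} proved global well-posedness for helical vorticities in $L^1$, in the class $t^{1/4}\|\omega(t)\|_{L^{4/3}}\to0$ as $t\to0$. This excludes filaments.
\item Vila \cite{V} proved that helical $H^1$ perturbations of a Lamb-Oseen vortex relax to that vortex.
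\end{itemize}
To our knowledge, neither existence nor uniqueness was known for general helical measures, and the large time behavior was unknown for general integrable vorticities.

The aim of this paper is to extend the whole planar theory to helical flows. We show that \emph{every} helical measure for which \eqref{morrey} is finite generates a global helical solution. It is unique under the sole requirement that the vorticity stay bounded in $L^1$ as $t\to0$. We also obtain scale invariant bounds and Lipschitz dependence on the data, both uniform in time, and convergence to the Lamb-Oseen vortex. The precise statement is Theorem \ref{main}.

The first difficulty is that \eqref{vort} yields no $L^1$ bound, the stretching term being as singular as the transport term. We overcome it by means of the decomposition
\begin{equation}\label{dec0}
u=V+\eta\frac{\xi}{|\xi|^2},\qquad V\cdot\xi=0,\qquad \dv V=0,
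\end{equation}
of Jiu, Lopes Filho, Niu and Nussenzveig Lopes \cite{JLNN}. They used it to control the vorticity as the viscosity tends to zero, for swirl of the order of the viscosity. In our problem the viscosity is fixed and the swirl is arbitrary, and the small parameter is time. By \eqref{dec0}, the velocity is determined by the components of $u$ and $\omega$ along $\xi$. These two scalars solve advection-diffusion equations whose sources are one derivative below the critical scaling. Since Nash's smoothing estimate does not depend on the drift, we obtain a scale invariant bound on a time interval which depends only on the mass of $\mu$.

The second difficulty is uniqueness in the presence of large filaments. We magnify the \emph{difference} of two solutions around a point where its scale invariant size is almost maximal. The limit is a nonzero solution, with zero initial data, of the equations linearized at a Lamb-Oseen vortex, and we show that no such solution exists. Rescaling at the initial time was used to identify the profile of a single solution in \cite{GG,GS,BG}, and blow-up at almost maximal points is familiar from \cite{KNSS}. Our rigidity statement relies on the weighted energy identity of \cite{GW}.

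Section 2 contains the basic facts on helical fields and the main theorem. Section 3 is devoted to the a priori estimates and to existence. Uniqueness, stability and the large time limit are established in Section 4.

\section{Preliminaries and main result}

We write $x=(x',x_3)$ and set
\[
R_\theta=\begin{pmatrix}\cos\theta&\sin\theta&0\\-\sin\theta&\cos\theta&0\\0&0&1\end{pmatrix},
\qquad S_\theta x=R_\theta x+\theta e_3,\qquad Jv=(v_2,-v_1,0).
\]
A scalar $f$ is \emph{helical} if $f\circ S_\theta=f$ for all $\theta\in\R$, and a vector field $v$ is helical if $v\circ S_\theta=R_\theta v$. For smooth objects this means
\begin{equation}\label{hel}
\xi\cdot\nabla f=0,\qquad \xi\cdot\nabla v=Jv,
\end{equation}
see \cite{ET}. Helical objects are $2\pi$-periodic in $x_3$, and we put $\D=\R^2\times(\R/2\pi\mathbb Z)$. If $|f|$ is a helical scalar, the horizontal slices of $|f|$ are rotations of one another, so that
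\[
\|f\|_p:=\|f(\cdot,x_3)\|_{L^p(\R^2)}=(2\pi)^{-1/p}\|f\|_{L^p(\D)}
\]
does not depend on $x_3$. For helical fields, $L^p$ always refers to this norm. We denote by $\bar f$ the mean of $f$ with respect to $x_3$, and $\tilde f=f-\bar f$. The letter $C$ stands for constants whose dependence on parameters is displayed when it matters.

An $\R^3$-valued Radon measure $\mu$ on $\R^3$ is helical if $\mu(S_\theta E)=R_\theta\mu(E)$ for all bounded Borel sets $E$. Its variation is then invariant under $S_\theta$. Hence there is a nonnegative measure $m$ on $\R^2$ such that
\begin{equation}\label{disint}
\int\varphi\,d|\mu|=\int_{\R^2}\int_\R\varphi(S_\theta(y,0))\,d\theta\,dm(y).
\end{equation}
We set $\|\mu\|=m(\R^2)=|\mu|(\D)/2\pi$, and we let $\M$ be the space of divergence free helical measures with $\|\mu\|<\infty$. By \eqref{disint},
\begin{equation}\label{mor}
|\mu|(B(x,\rho))\le2\rho\|\mu\|,\qquad |\mu|(B(0,\rho))\ge\rho\,m(\{|y|<\rho/2\}).
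\end{equation}
Thus $\|\mu\|$ is equivalent to the Morrey norm \eqref{morrey} on helical measures.

Let $\K_t$ be the kernel of $e^{t\Delta}\mathbb P\dv$ on $\R^3$, where $\mathbb P$ is the Leray projector. We use the classical bound (see \cite{KNSS})
\begin{equation}\label{oseen}
|\K_t(x)|\le C(\sqrt t+|x|)^{-4}.
\end{equation}
A divergence free field $u$ is a \emph{mild solution} on a time interval if, for all $s<t$ in that interval,
\begin{equation}\label{mild}
u(t)=e^{(t-s)\Delta}u(s)-\int_s^t\K_{t-\sigma}*(u\otimes u)(\sigma)\,d\sigma .
\end{equation}

The next two lemmas say that helical fields obey the planar heat and Biot-Savart estimates; compare \cite{GH2}.

\begin{lem}\label{heat}
Let $1\le p\le q\le\infty$ and $t>0$, and let $|f|$ be helical. Then
\[
\|e^{t\Delta}f\|_q+t^{1/2}\|\nabla e^{t\Delta}f\|_q+t^{1/2}\|\K_t*f\|_q\le Ct^{\frac1q-\frac1p}\|f\|_p ,
\]
where the norms on the left are understood on any slice. When $p=1$, the function $f$ may be replaced by a helical measure. If $f$ is helical, then also $\|e^{t\Delta}\tilde f\|_p\le Ce^{-t}\|f\|_p$.
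\end{lem}

\begin{proof}
The three kernels on the left are bounded by $Ck$, where $k(x)=\sqrt t\,(\sqrt t+|x|)^{-4}$. Let $1+1/q=1/r+1/p$. Young's inequality on each slice gives
\[
\|k*|f|\|_q\le\|f\|_p\int_\R\|k(\cdot,x_3)\|_{L^r(\R^2)}\,dx_3=Ct^{\frac1r-1}\|f\|_p .
\]
For a measure we use \eqref{disint} in the same way. The last assertion holds because the heat kernel of the circle differs from its mean by $O(e^{-t})$ in $L^1$.
\end{proof}

\begin{lem}\label{BS}
Let $v\in L^4$ be a smooth, divergence free, helical field and let $f=\curl v$. Then
\begin{equation}\label{rep}
e^{t\Delta}v=\int_t^\infty\curl e^{s\Delta}f\,ds .
\end{equation}
For $2<q\le\infty$ and $1\le p\le\infty$ we have, whenever the right-hand sides are finite,
\begin{align}
&\|v-e^{t\Delta}v\|_1\le Ct^{\frac12}\|f\|_1,\qquad \|e^{t\Delta}v\|_q\le C_qt^{\frac1q-\frac12}\|f\|_1,\label{split}\\
&\|v\|_4\le C\|f\|_{4/3},\qquad \|\tilde v\|_p\le C\|f\|_p.\label{hls}
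\end{align}
\end{lem}

\begin{proof}
We have $\curl f=-\Delta v$ and $\|e^{s\Delta}v\|_\infty\le Cs^{-1/4}\|v\|_4\to0$ as $s\to\infty$, whence \eqref{rep}. Together with Lemma \ref{heat}, this gives \eqref{split} and the second estimate in \eqref{hls}. It also gives $|v|\le C|x|^{-2}*|f|$. All slices of $|f|$ have the same symmetric decreasing rearrangement $f^*$. We apply the Riesz rearrangement inequality on each slice and then integrate in the vertical variable. For $h\ge0$ on $\R^2$ this yields
\[
\int_{\R^2}h(x')|v(x',0)|\,dx'\le C\iint\frac{h^*(x')f^*(y')}{|x'-y'|}\,dx'dy'\le C\|h\|_{L^{4/3}}\|f\|_{4/3},
\]
by the Hardy-Littlewood-Sobolev inequality. Duality completes the proof.
\end{proof}

We now recall the decomposition of \cite{JLNN}. It is convenient to use the unit field $\tau=\xi/|\xi|$, which is helical and has bounded first and second derivatives.

\begin{lem}\label{dec}
Let $v$ be as in Lemma \ref{BS}, and set $a=v\cdot\tau$, $b=\tau\cdot\curl v$ and $V=v-a\tau$. Then $a$, $b$ and $V$ are helical, $\dv V=0$, and
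\begin{equation}\label{curlV}
\curl V=\Big(b+\frac{2a}{|\xi|^2}\Big)\tau .
\end{equation}
Consequently,
\begin{equation}\label{recover}
\|v\|_4\le C\big(\|a\|_4+\|b\|_{4/3}\big).
\end{equation}
\end{lem}

\begin{proof}
The symmetry is clear, and $\dv(a\tau)=\xi\cdot\nabla(a/|\xi|)=0$. Since $V\cdot\nabla\xi=\xi\cdot\nabla V=JV$ and $\curl\xi=-2e_3$, we have
\[
0=\nabla(V\cdot\xi)=2JV-2V\times e_3+\xi\times\curl V=\xi\times\curl V .
\]
So $\curl V$ is parallel to $\tau$. Moreover $\tau\cdot\curl(a\tau)=a\,\tau\cdot\curl\tau=-2a/|\xi|^2$, and \eqref{curlV} follows. As $|\xi|^{-2}\in L^2(\R^2)$, estimate \eqref{hls} gives $\|V\|_4\le C(\|b\|_{4/3}+\|a\|_4)$.
\end{proof}

\begin{defn}\label{sol}
Let $\mu\in\M$ and $0<T\le\infty$. A \emph{helical solution} of \eqref{NS} on $(0,T)$ is a helical mild solution $u\in C((0,T);L^4)$ whose vorticity satisfies
\begin{enumerate}
\item $\limsup_{t\to0}\|\omega(t)\|_1<\infty$;
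\item $\omega(t)\to\mu$ in the sense of distributions as $t\to0$.
\end{enumerate}
\end{defn}

These are the conditions used for planar flows in \cite{GG}. The requirement $u(t)\in L^4$ ensures that $u$ is given by the Biot-Savart law. Let
\[
G(y)=\frac1{4\pi}e^{-|y|^2/4},\qquad v^G(y)=\frac{y^\perp}{2\pi|y|^2}\big(1-e^{-|y|^2/4}\big),\qquad y\in\R^2,
\]
where $y^\perp=(-y_2,y_1)$. The Lamb-Oseen vortex of circulation $\alpha\in\R$ around the vertical axis has velocity $\alpha t^{-1/2}(v^G(x'/\sqrt t),0)$ and vorticity $\alpha t^{-1}G(x'/\sqrt t)e_3$. Our main result reads as follows.

\begin{thm}\label{main}
Let $A>0$, and let $\mu\in\M$ satisfy $\|\mu\|\le A$.
\begin{enumerate}
\item Problem \eqref{NS} has a helical solution $u$ on $(0,\infty)$, and every helical solution on an interval $(0,T)$ is its restriction. It is smooth for $t>0$, and
\begin{equation}\label{bounds}
\sup_{t>0}\Big(\|\omega(t)\|_1+t\|\omega(t)\|_\infty+t^{\frac14}\|u(t)\|_4+t^{\frac12}\|u(t)\|_\infty\Big)\le C(A).
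\end{equation}
\item If $u^1,u^2$ are the solutions with data $\mu^1,\mu^2\in\M$ of norm at most $A$, then
\begin{equation}\label{lip}
\sup_{t>0}\Big(\|\omega^1(t)-\omega^2(t)\|_1+t^{\frac12}\|u^1(t)-u^2(t)\|_\infty\Big)\le C(A)\|\mu^1-\mu^2\|.
\end{equation}
Moreover, if $\mu_n\in\M$, $\|\mu_n\|\le A$ and $\mu_n\to\mu$ in distributions, then the corresponding solutions converge to $u$ locally uniformly in $\R^3\times(0,\infty)$.
\item With $\alpha=\mu_3(\D)/2\pi$, we have
\begin{equation}\label{asym}
\lim_{t\to\infty}t^{1-\frac1p}\Big\|\omega(t)-\frac\alpha tG\Big(\frac{x'}{\sqrt t}\Big)e_3\Big\|_p=0,\qquad1\le p\le\infty .
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
The space $\M$ contains every countable family of helical filaments whose circulations $\alpha_j$ and radii $r_j\ge0$ satisfy $\sum_j|\alpha_j|(1+r_j^2)^{1/2}<\infty$. It also contains helical vortex sheets of finite mass, whose vortex lines need not be parallel to $\xi$. By \eqref{mor}, Theorem \ref{main} removes the smallness assumption of \cite{GM} for helical data.
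\end{rem}

\begin{rem}
Dilations change the pitch of the helices but preserve the mass of $\mu$ per unit height, as well as \eqref{bounds} and \eqref{lip}. Hence the theorem holds for every pitch with the same constants. A general viscosity $\nu$ is reduced to one by passing to $\nu^{-1}u(x,t/\nu)$.
\end{rem}

\section{Global existence and a priori estimates}

We start with two standard tools. The first is Kato's local theory \cite{K} in the space $L^4$, which is subcritical for helical fields.

\begin{lem}\label{local}
There is $c_0>0$ with the following property. Let $u_0\in L^4$ be helical and divergence free, and let $N=\|u_0\|_4$. There is a unique maximal helical mild solution $u\in C([0,T^*);L^4)$ with $u(0)=u_0$. It is smooth for $t>0$, one has $T^*>c_0N^{-4}$, and for $0<t\le c_0N^{-4}$ and $k\ge0$,
\[
\|u(t)\|_4\le2N,\quad\|\nabla u(t)\|_4\le CNt^{-\frac12},\quad\|\nabla^ku(t)\|_\infty\le C_kNt^{-\frac14-\frac k2}.
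\]
If $\omega_0=\curl u_0\in L^1$, then $\omega\in C([0,T^*);L^1)$,
\begin{equation}\label{vmild}
\omega(t)=e^{t\Delta}\omega_0+\int_0^t\curl e^{(t-s)\Delta}(u\times\omega)(s)\,ds,
\end{equation}
and $\|\nabla\omega(t)\|_1\le Ct^{-1/2}\|\omega_0\|_1$ for $0<t\le c_0N^{-4}$.
\end{lem}

\begin{proof}
By Lemma \ref{heat}, the bilinear term in \eqref{mild} has norm at most $CT^{1/4}$ on $C([0,T];L^4)$, which gives uniqueness. The same bound holds for the norm
\[
\sup_{0<t\le T}\big(\|u\|_4+t^{\frac14}\|u\|_\infty+t^{\frac12}\|\nabla u\|_4+t^{\frac34}\|\nabla u\|_\infty\big).
\]
Hence the Picard iterates, which are helical, converge when $NT^{1/4}$ is small. Their curls satisfy the iterated version of \eqref{vmild}. Under the same smallness condition, Lemma \ref{heat} shows that they converge in the norm $\sup_t(\|\omega\|_1+t^{1/2}\|\nabla\omega\|_1)$. The bounds on higher derivatives follow from the smoothing estimates for bounded mild solutions \cite[Section 4]{KNSS}, applied on $[t/2,t]$.
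\end{proof}

The second tool is Nash's estimate \cite{N}; see \cite{CL} for its use in the planar problem.

\begin{lem}\label{nash}
Let $u$ be a smooth, bounded, divergence free helical field on $\R^3\times[s,t]$, and let $P(t,s)$ be the solution operator of $\partial_tf+u\cdot\nabla f-\Delta f=0$. For helical scalars $f$ and $1\le p\le q\le\infty$,
\[
\|P(t,s)f\|_q\le C(t-s)^{\frac1q-\frac1p}\|f\|_p,
\]
with a constant which is independent of $u$.
\end{lem}

\begin{proof}
The operator preserves helical symmetry and contracts every $L^p$ norm. Solutions satisfy $\frac d{dt}\|f\|_2^2=-2\|\nabla f\|_2^2$. The planar Nash inequality on a slice gives $\|f\|_2^2\le C\|f\|_1\|\nabla f\|_2$, and the case $(p,q)=(1,2)$ follows. The adjoint equation has the same form, which gives the case $(2,\infty)$. We conclude by composition and interpolation.
\end{proof}

\begin{thm}\label{exist}
\begin{enumerate}
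\item For $\mu\in\M$ with $\|\mu\|\le A$, there is a helical solution on $(0,\infty)$ such that, for all $t>0$ and $k\ge0$,
\begin{equation}\label{apriori}
\|\omega(t)\|_1+t^{\frac14}\|u(t)\|_4\le C(A),\qquad\|\nabla^ku(t)\|_\infty\le C_k(A)t^{-\frac{k+1}2}.
\end{equation}
\item Every helical solution on $(0,T)$ extends to $(0,\infty)$, and satisfies \eqref{apriori} for any $A>\limsup_{t\to0}\|\omega(t)\|_1$. It also satisfies \eqref{vmild} with $\omega_0=\mu$, and
\begin{equation}\label{mild0}
u(t)=H_\mu(t)-\int_0^t\K_{t-s}*(u\otimes u)(s)\,ds,\qquad H_\mu(t):=\int_t^\infty\curl e^{s\Delta}\mu\,ds .
\end{equation}
\end{enumerate}
\end{thm}

\begin{proof}
In Steps I--III, $u$ is the solution given by Lemma \ref{local}, with $u_0\in L^4$ and $\|\omega_0\|_1\le A$. We prove that $T^*=\infty$ and that \eqref{apriori} holds, with constants independent of $\|u_0\|_4$.

\medskip
{\bf Step I.} We first reduce everything to one norm. Suppose that $T<T^*$ and
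\begin{equation}\label{boot}
t^{\frac14}\|u(t)\|_4\le M\quad\text{for }0<t\le T.
\end{equation}
We claim that, on $(0,T]$,
\begin{equation}\label{cond}
\begin{gathered}
\|\nabla^ku(t)\|_\infty\le C_k(M)t^{-\frac{k+1}2},\qquad\|\nabla u(t)\|_4\le C(M)t^{-\frac34},\\
\|\omega(t)\|_1+t^{\frac12}\|\nabla\omega(t)\|_1\le C(A,M).
\end{gathered}
\end{equation}
The first line follows from Lemma \ref{local} with initial time $(1-\varepsilon)t$, where $\varepsilon=\frac12\min(1,c_0M^{-4})$. Next, let $D=\sup_{[0,T]}\|\omega\|_1$, which is finite. Then
\[
\|(u\times\omega)(s)\|_1\le\|u(s)\|_4\|\omega(s)\|_1^{3/4}\|\omega(s)\|_\infty^{1/4}\le C(M)D^{3/4}s^{-1/2}.
\]
By \eqref{vmild}, $D\le A+C(M)D^{3/4}$, and therefore $D\le C(A,M)$. Restarting once more at $(1-\varepsilon)t$ gives the bound on $\nabla\omega$.

\medskip
{\bf Step II.} We now use the decomposition to prove \eqref{boot} for short times. Let $a=u\cdot\tau$, $b=\omega\cdot\tau$ and $L=\partial_t+u\cdot\nabla-\Delta$. The pressure $p=(-\Delta)^{-1}\dv\dv(u\otimes u)\in L^2(\D)$ is helical, so $\tau\cdot\nabla p=0$. Summing over $j$, we obtain
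\begin{equation}\label{eqa}
La=u\cdot(u\cdot\nabla\tau)-2\partial_j\tau\cdot\partial_ju-u\cdot\Delta\tau .
\end{equation}
Since $\omega_j(\partial_ju_i-\partial_iu_j)=0$, relation \eqref{hel} shows that the tangential part of the stretching term is
\[
\tau\cdot(\omega\cdot\nabla u)=\omega\cdot(\tau\cdot\nabla u)=\frac{\omega\cdot Ju}{|\xi|}.
\]
It contains no derivative of $u$ other than $\omega$ itself. Hence \eqref{vort} gives
\begin{equation}\label{eqb}
Lb=\frac{\omega\cdot Ju}{|\xi|}+\omega\cdot(u\cdot\nabla\tau)-2\partial_j\tau\cdot\partial_j\omega-\omega\cdot\Delta\tau .
\end{equation}

Assume \eqref{boot} with $T\le1$. Interpolation in \eqref{cond} gives $\|\omega\|_{4/3}\le Ct^{-1/4}$ and $\|\nabla\omega\|_{4/3}\le Ct^{-3/4}$. Therefore
\begin{align*}
\|La\|_4+\|Lb\|_{4/3}&\le C(1+\|u\|_\infty)\big(\|u\|_4+\|\omega\|_{4/3}\big)+C\|\nabla u\|_4+C\|\nabla\omega\|_{4/3}\\
&\le C(A,M)t^{-3/4}.
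\end{align*}
For $0<s<t\le T$, Duhamel's formula yields
\[
\|a(t)\|_4+\|b(t)\|_{4/3}\le\|P(t,s)a(s)\|_4+\|P(t,s)b(s)\|_{4/3}+C(A,M)t^{1/4}.
\]
We write $a(s)=\tau\cdot(u(s)-e^{t\Delta}u(s))+\tau\cdot e^{t\Delta}u(s)$. By \eqref{split} and Lemma \ref{nash}, the first two terms on the right are at most
\[
C\big((t-s)^{-3/4}t^{1/2}+t^{-1/4}+(t-s)^{-1/4}\big)\|\omega(s)\|_1,
\]
where $C$ is an absolute constant. Letting $s\to0$ and using \eqref{recover}, we arrive at
\begin{equation}\label{key}
t^{\frac14}\|u(t)\|_4\le C_*A+C(A,M)t^{\frac12},\qquad0<t\le T,
\end{equation}
with $C_*$ \emph{independent of $M$}.

Take $M=3C_*A$, and choose $t_0=t_0(A)\in(0,1]$ such that $C(A,M)t_0^{1/2}\le C_*A$. The function $t^{1/4}\|u(t)\|_4$ is continuous and vanishes at $t=0$. By \eqref{key}, it stays below $2C_*A$ on $[0,t_0]\cap[0,T^*)$. Lemma \ref{local} then shows that $T^*>t_0$, and \eqref{cond} holds on $(0,t_0]$.

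\medskip
{\bf Step III.} For $t\ge t_0$ we use an energy estimate, separating the vertical mean from the fluctuation as in \cite{V}. Call a field \emph{columnar} if it has the form $f_\theta(r)e_\theta+f_3(r)e_3$ in cylindrical coordinates. The vertical mean of a smooth divergence free helical field is equivariant under rotations and divergence free, hence columnar. If $f$ and $h$ are columnar, then $f\cdot\nabla h=-r^{-1}f_\theta h_\theta e_r$ is orthogonal to all columnar fields.

Let $v(t)=e^{(t-t_0)\Delta}\bar u(t_0)$, which is columnar, and let $w=u-v$. By Step II, Lemma \ref{heat} and Lemma \ref{BS},
\[
\|v(t)\|_4\le C(A)t^{-1/4},\quad\|\nabla v(t)\|_\infty\le C(A)t^{-1},\quad\|w(t_0)\|_2=\|\tilde u(t_0)\|_2\le C(A).
\]
The field $w$ solves the Stokes system with force $-\dv(u\otimes u)$, where $u\otimes u\in C([t_0,T^*);L^2)$. Thus it satisfies the energy identity. Since $v$ does not depend on $x_3$, $\tilde u=\tilde w$ and $(\bar u\cdot\nabla v)\cdot\bar w=0$, that identity reads
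\[
\frac12\frac d{dt}\|w\|_2^2+\|\nabla w\|_2^2=-\frac1{2\pi}\int_\D(u\cdot\nabla v)\cdot w=-\frac1{2\pi}\int_\D(\tilde w\cdot\nabla v)\cdot\tilde w .
\]
By Poincar\'e's inequality in $x_3$, the right-hand side is at most
\[
C_1(A)t^{-1}\min\big(\|w\|_2^2,\|\nabla w\|_2^2\big).
\]
We use Gronwall's lemma for $t\le2C_1(A)$, and absorb this term into the dissipation afterwards. Together with Ladyzhenskaya's inequality on a slice, this gives
\[
\int_{t_0}^{T^*}\|w\|_4^4\,dt\le C\sup_{[t_0,T^*)}\|w\|_2^2\int_{t_0}^{T^*}\|\nabla w\|_2^2\,dt\le C(A).
\]
Consequently,
\begin{equation}\label{L4L4}
\int_s^t\|u\|_4^4\,d\sigma\le C(A)\big(1+\log(t/s)\big),\qquad t_0\le s\le t<T^*.
\end{equation}

Suppose that $\|u\|_4$ increases from a value $N$ to $4N$. By Lemma \ref{local}, at least $c_0N^{-4}$ units of time elapse after it last takes the value $N$. During that period $\int\|u\|_4^4$ increases by at least $c_0$. It follows that
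\begin{equation}\label{doubling}
\|u(t)\|_4\le4^{1+I/c_0}\|u(s)\|_4,\qquad I=\int_s^t\|u\|_4^4\,d\sigma .
\end{equation}
Taking $s=t_0$, we see that $T^*=\infty$ and that $\|u\|_4\le C(A)$ on $[t_0,2t_0]$. If $t\ge2t_0$, then \eqref{L4L4} provides $s\in[t/2,t]$ with $\|u(s)\|_4^4\le C(A)/t$, and \eqref{doubling} gives $t^{1/4}\|u(t)\|_4\le C(A)$. So \eqref{boot} holds for all time with $M=C(A)$, and Step I yields \eqref{apriori}.

\medskip
{\bf Step IV.} We prove (1). Let $u_n$ be the solution with initial velocity $H_\mu(1/n)\in L^4$. Its initial vorticity is $e^{\Delta/n}\mu$, of $L^1$ norm at most $A$, so \eqref{apriori} holds uniformly in $n$. From \eqref{mild} we get
\[
\|u_n(t)-u_n(s)\|_\infty\le C(A)s^{-1}\sqrt{t-s}.
\]
Therefore a subsequence converges, locally uniformly on $\R^3\times(0,\infty)$ and with all spatial derivatives. The limit $u$ is helical and satisfies \eqref{apriori}. It satisfies \eqref{mild} by dominated convergence, and hence $u\in C((0,\infty);L^4)$. Testing the equation $\partial_t\omega_n-\Delta\omega_n=\curl(u_n\times\omega_n)$ with $\varphi\in C_c^\infty(\R^3;\R^3)$, we find
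\begin{equation}\label{trace}
\big|\langle\omega_n(t)-\omega_n(0),\varphi\rangle\big|\le C(A,\varphi)(t+\sqrt t).
\end{equation}
This estimate passes to the limit and shows that $\omega(t)\to\mu$ as $t\to0$.

\medskip
{\bf Step V.} Finally we prove (2). For small $s>0$, the solution coincides after time $s$ with the solution of Lemma \ref{local} issued from $u(s)$, and $\|\omega(s)\|_1\le A$. Steps I--III show that it is global, and letting $s\to0$ gives \eqref{apriori}. By \eqref{rep},
\[
e^{(t-s)\Delta}u(s)=\int_{t-s}^\infty\curl e^{\sigma\Delta}\omega(s)\,d\sigma .
\]
The integrand is bounded by $C\sigma^{-3/2}$. It converges pointwise to $\curl e^{\sigma\Delta}\mu$ as $s\to0$, by Definition \ref{sol} and \eqref{mor}. Moreover, $\|\K_{t-\sigma}*(u\otimes u)(\sigma)\|_\infty\le C(t-\sigma)^{-3/4}\sigma^{-3/4}$. So we may let $s\to0$ in \eqref{mild} and obtain \eqref{mild0}. The same argument, with $\|(u\times\omega)(\sigma)\|_1\le C\sigma^{-1/2}$, gives \eqref{vmild}.
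\end{proof}

\section{Proof of the main result}

We need a class of flows which is stable under changes of scale and passage to the limit. A smooth mild solution $v$ on $\R^3\times(0,\infty)$ is called \emph{admissible} if there are constants $K_k$ such that
\begin{equation}\label{adm}
\|\nabla^kv(t)\|_\infty\le K_kt^{-\frac{k+1}2},\qquad\int_{B(x,\rho)}\big(|\curl v(t)|+t|v(t)|^4\big)\le K_0\rho
\end{equation}
for all $k$, $t$, $x$ and $\rho$. Helical solutions are admissible, by Theorem \ref{exist} and \eqref{mor}. The rescaling
\[
v^{x_0,\lambda}(x,t)=\lambda v(x_0+\lambda x,\lambda^2t)
\]
preserves \eqref{adm}. The proof of \eqref{trace} shows that $\curl v(t)$ converges as $t\to0$, in distributions and at a rate depending only on $K_0$ and the test function. We call the limit the initial vorticity of $v$. It is a divergence free measure with finite Morrey norm \eqref{morrey}.

Given admissible flows $v^1,v^2$, we consider on an interval $(0,T]$ the linear equation
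\begin{equation}\label{lin}
W(t)=F(t)-\int_0^t\K_{t-s}*(v^1\otimes W+W\otimes v^2)(s)\,ds,
\end{equation}
where $F(t)=e^{(t-s)\Delta}F(s)$ for $0<s<t$. By a solution we mean a continuous field $W$ whose spatial derivatives are bounded on $\R^3\times[s,T]$ for each $s>0$, and for which
\[
[W]_T:=\sup_{0<t\le T}\sqrt t\,\|W(t)\|_\infty<\infty .
\]
H\"older's inequality and \eqref{adm} give $\int_{B(x,\rho)}|v^i(s)|\le C\rho^{5/2}s^{-1/4}$. Summing over dyadic shells with the help of \eqref{oseen}, we obtain
\begin{equation}\label{dom}
\|\K_{t-s}*(v^1\otimes W+W\otimes v^2)(s)\|_\infty\le C[W]_T(t-s)^{-3/4}s^{-3/4}.
\end{equation}
In particular the integral in \eqref{lin} converges absolutely.

\begin{lem}\label{compact}
Solutions of \eqref{lin} satisfy
\begin{equation}\label{Wder}
\|\nabla^kW(t)\|_\infty\le C_k[W]_Tt^{-\frac{k+1}2},\qquad0<t\le T,
\end{equation}
where $C_k$ depends only on $k$ and the constants in \eqref{adm}.

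Let $v_n^1,v_n^2$ be admissible with the same constants, and let $W_n$ solve the corresponding equation \eqref{lin} with $[W_n]_T\le1$ and $[F_n]_T\to0$. Then a subsequence of $(v_n^1,v_n^2,W_n)$ converges, with all spatial derivatives, locally uniformly on $\R^3\times(0,\infty)$ for the flows and on $\R^3\times(0,T]$ for $W_n$. The limits $v^1,v^2$ are admissible, and their initial vorticities are the limits of those of $v_n^1,v_n^2$. The limit $W$ solves \eqref{lin} with $F=0$.
\end{lem}

\begin{proof}
By scaling, it suffices to prove \eqref{Wder} at $t=1$. Restarting \eqref{lin} at time $1/2$ and differentiating, we get for $1/2<t\le1$
\[
\|\nabla^kW(t)\|_\infty\le\frac{C\|\nabla^{k-1}W(\frac12)\|_\infty}{(t-\frac12)^{1/2}}+C_k\sum_{j\le k}\int_{1/2}^t\frac{\|\nabla^jW(s)\|_\infty}{(t-s)^{1/2}}\,ds .
\]
Induction on $k$ and the singular Gronwall lemma give \eqref{Wder}. The restarted equation also gives equicontinuity in time, so we can extract a subsequence as in Step IV above. By \eqref{oseen} and \eqref{dom}, dominated convergence applies to \eqref{mild} and \eqref{lin}. The assertion on initial vorticities follows from the uniform rate in \eqref{trace}.
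\end{proof}

Rescaling may turn helical symmetry into translation invariance. Let $f_n$ be helical fields, and suppose that $f_n^{x_n,\lambda_n}\to f$ as in Lemma \ref{compact}. By \eqref{hel},
\[
\big(\xi(x_n)+\lambda_nJx\big)\cdot\nabla f_n^{x_n,\lambda_n}=\lambda_nJf_n^{x_n,\lambda_n}.
\]
Dividing by $|\xi(x_n)|$, we see that
\begin{equation}\label{sym1}
e\cdot\nabla f=0\quad\text{if }|\xi(x_n)|/\lambda_n\to\infty\text{ and }\tau(x_n)\to e .
\end{equation}
The rescaled fields have vertical period $2\pi/\lambda_n$, and therefore
\begin{equation}\label{sym2}
\partial_3f=0\quad\text{if }\lambda_n\to\infty .
\end{equation}
We call a collection of fields \emph{symmetric} if all of them are helical, or if all of them are invariant under the translations in one common direction.

The next lemma identifies the small scale limits of a symmetric flow. We use the following theorem of Gallay and Wayne \cite[Proposition 1.3]{GW}, see also \cite[Theorem 1.1]{GGL}. \emph{Let $\varpi\in C((0,T);L^1(\R^2)\cap L^\infty(\R^2))$ solve the planar vorticity equation. If $\varpi$ is bounded in $L^1$ and $\varpi(t)\rightharpoonup\alpha\delta_0$ as $t\to0$, where $\alpha\in\R$, then $\varpi(x,t)=\alpha t^{-1}G(x/\sqrt t)$.}

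\begin{lem}\label{tangent}
Let $v$ be a symmetric admissible flow, let $x_n\in\R^3$ and $\lambda_n\to0$, and suppose that $v^{x_n,\lambda_n}\to v_\infty$ as in Lemma \ref{compact}. Then $v_\infty$ is zero or a Lamb-Oseen vortex around a straight line. In particular, it is determined by its initial vorticity.
\end{lem}

\begin{proof}
By \eqref{sym1} and $|\xi|\ge1$, we may assume that $v_\infty$ is invariant in a direction $e$. Let $\mu$ be the initial vorticity of $v$. In both the helical and the translation invariant case, $|\mu|=\int\ell_y\,dm(y)$. Here $y\in\R^2$ labels the orbits $\Gamma_y$ of the symmetry group, $\ell_y$ is a measure on $\Gamma_y$ with $\ell_y(B(x,\rho))\le2\rho$, and $m$ is finite by the Morrey bound; see \eqref{disint} and \eqref{mor}.

Distinct orbits lie at a positive distance from each other. After extracting a subsequence, there is thus at most one label $y_*$ with $\liminf_n\dist(x_n,\Gamma_{y_*})=0$. Fix $R>0$, and let $Y_n$ be the set of $y\ne y_*$ whose orbit meets $B(x_n,R\lambda_n)$. Every $y$ belongs to finitely many $Y_n$ only, so $m(Y_n)\to0$. Hence
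\[
\lambda_n^{-1}|\mu|\big(B(x_n,R\lambda_n)\setminus\Gamma_{y_*}\big)\le2R\,m(Y_n)\to0,
\]
where $\Gamma_{y_*}$ is empty if there is no such label. Along a further subsequence, the curves $\lambda_n^{-1}(\Gamma_{y_*}-x_n)$ either leave every ball or converge locally to a line parallel to $e$. The initial vorticity $\mu_\infty$ of $v_\infty$ is the limit of the measures $\lambda_n^{-1}\mu(x_n+\lambda_n\,\cdot)$, so it is carried by such a line. It is also invariant along $e$ and divergence free. In suitable orthonormal coordinates we conclude that $e=e_3$ and $\mu_\infty=\alpha\delta_0(x')e_3$, with $\alpha\in\R$.

Write $v_\infty=(v',v_3)$, a function of $(x',t)$. Letting $\rho\to\infty$ in \eqref{adm}, we find
\[
\|\curl v_\infty(t)\|_{L^1(\R^2)}+t\|v_\infty(t)\|_{L^4(\R^2)}^4\le K_0 .
\]
Equation \eqref{mild} splits into the planar Navier-Stokes equations for $v'$ and
\begin{equation}\label{passive}
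\partial_tv_3+v'\cdot\nabla v_3=\Delta v_3 .
\end{equation}
Since $v'\in L^4$, it is given by the Biot-Savart law. Its curl is continuous in $L^1\cap L^\infty$ for $t>0$, by Duhamel's formula. The theorem quoted above shows that $v'=\alpha t^{-1/2}v^G(x'/\sqrt t)$.

It remains to prove that $v_3=0$. Up to a rotation, $\nabla v_3$ is the horizontal part of $\curl v_\infty$. It is therefore bounded in $L^1$, and tends to zero in distributions as $t\to0$. By Sobolev's inequality $v_3$ is bounded in $L^2$, and so $v_3(t)\rightharpoonup0$ in $L^2$. Duhamel's formula for \eqref{passive} from time zero now gives
\[
\|v_3(t)\|_{L^1}\le\int_0^t\|v'\|_{L^\infty}\|\nabla v_3\|_{L^1}\,ds\le C\sqrt t .
\]
As the $L^1$ norm is nonincreasing along \eqref{passive}, $v_3$ vanishes identically.
\end{proof}

We turn to the Liouville property of the linearized equations. No spatial decay of the solution is assumed.

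\begin{lem}\label{liouville}
Let $v^1=v^2=v$ be a Lamb-Oseen vortex around the vertical axis. If $W$ is independent of $x_3$ and solves \eqref{lin} on $(0,1]$ with $F=0$, then $W=0$.
\end{lem}

\begin{proof}
In this proof $x,y,z$ denote points of $\R^2$, and $\langle y\rangle=(1+|y|^2)^{1/2}$.

\medskip
{\bf Step I.} We show that
\begin{equation}\label{decay}
|W(x,t)|\le Ct^{-1/2}\langle x/\sqrt t\rangle^{-5/2}.
\end{equation}
After integration in $x_3$, the kernel in \eqref{lin} is bounded by $C(\sqrt{t-s}+|x-z|)^{-3}$. Suppose that
\[
|v(z,s)||W(z,s)|\le Cs^{-1}\langle z/\sqrt s\rangle^{-k}
\]
for some $k\in(0,3)$, $k\ne2$, and let $|x|\ge\sqrt t$. The region $|z|\ge|x|/2$ contributes to \eqref{lin} at most
\[
C|x|^{-k}\int_0^t(t-s)^{-\frac12}s^{\frac k2-1}\,ds=Ct^{\frac{k-1}2}|x|^{-k}.
\]
The region $|z|\le|x|/2$ contributes at most
\[
C|x|^{-3}\int_0^t\Big(1+\big(|x|/\sqrt s\big)^{2-k}\Big)\,ds\le C\big(t|x|^{-3}+t^{\frac k2}|x|^{-1-k}\big).
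\]
Together with $[W]_1<\infty$, this gives $|W|\le Ct^{-1/2}\langle x/\sqrt t\rangle^{-k}$ everywhere. Since $|v|\le Cs^{-1/2}\langle z/\sqrt s\rangle^{-1}$, we may apply this successively with $k=1$, $3/2$ and $5/2$, which proves \eqref{decay}.

The component $W_3$ solves $\partial_tW_3+v\cdot\nabla W_3=\Delta W_3$. Its $L^1(\R^2)$ norm is nonincreasing, and is $O(\sqrt t)$ by \eqref{decay}. Hence $W_3=0$.

\medskip
{\bf Step II.} Put $y=x/\sqrt t$ and $\sigma=\log t\le0$. Write $(W_1,W_2)=t^{-1/2}Z(y,\sigma)$ and $g=\partial_1Z_2-\partial_2Z_1$. Then $\dv Z=0$ and
\begin{equation}\label{geq}
\mathcal Pg:=\partial_\sigma g+\alpha v^G\cdot\nabla g-\Big(\Delta+\frac y2\cdot\nabla+1\Big)g=-\alpha Z\cdot\nabla G .
\end{equation}
By \eqref{Wder}, all spatial derivatives of $Z$ are bounded uniformly in $\sigma$. Interpolating with \eqref{decay} on unit discs, we get $|g|\le C\langle y\rangle^{-9/4}$. The decay of $Z$ also implies that $\int g\,dy=0$ and that $Z$ is the Biot-Savart field of $g$.

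The functions $\Phi=e^{-|y|^2/6}$ and $\Psi=e^{-\sigma/16}|y|^{-9/4}$ are radial, so $v^G\cdot\nabla$ annihilates them. For $|y|\ge9$ we compute
\[
\mathcal P\Phi=\Big(\frac{|y|^2}{18}-\frac13\Big)\Phi\ge\Phi,\qquad\mathcal P\Psi=\frac1{16}\Big(1-\frac{81}{|y|^2}\Big)\Psi\ge0 .
\]
Choose $K$ so large that $|\mathcal Pg|\le K\Phi$ everywhere and $|g|\le K\Phi$ for $|y|\le9$. Given $\varepsilon>0$, we have $|g|\le\varepsilon\Psi$ at every sufficiently negative time. The maximum principle in $\{|y|\ge9\}$ gives $|g|\le K\Phi+\varepsilon\Psi$ for all $\sigma\le0$. We let $\varepsilon\to0$ and interpolate once more, to obtain
\begin{equation}\label{gauss}
|g|+|\nabla g|+|\nabla^2g|\le Ce^{-|y|^2/7}.
\end{equation}

\medskip
{\bf Step III.} The remaining computation is that of \cite{GW}. By \eqref{gauss}, the quantity $E(\sigma)=\int g^2G^{-1}dy$ is bounded on $(-\infty,0]$, and we may multiply \eqref{geq} by $g/G$ and integrate. The transport term disappears because $\dv(v^G/G)=0$. So does the right-hand side, since
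\[
\int\frac gG\,Z\cdot\nabla G\,dy=-\frac12\int g\,y\cdot Z\,dy=\frac1{4\pi}\iint\frac{y\cdot z^\perp}{|y-z|^2}g(y)g(z)\,dy\,dz=0
\]
by antisymmetry. Finally, $(\Delta+\frac y2\cdot\nabla+1)g=\dv(G\nabla(g/G))$. The Gaussian Poincar\'e inequality and $\int g\,dy=0$ give
\[
E'=-2\int G|\nabla(g/G)|^2\,dy\le-E .
\]
Thus $E(\sigma)\le e^{\sigma_0-\sigma}\sup E$ for all $\sigma_0<\sigma$. Letting $\sigma_0\to-\infty$, we find $g=0$, and hence $Z=0$.
\end{proof}

\begin{prop}\label{rigid}
Let $v^1,v^2$ be admissible flows with the same initial vorticity, and let $W$ solve \eqref{lin} on $(0,T]$ with $F=0$. If $(v^1,v^2,W)$ is symmetric, then $W=0$.
\end{prop}

\begin{proof}
If $[W]_s=0$ for some $s>0$, then $W=0$ by Gronwall's lemma, since $v^1$ and $v^2$ are bounded after time $s$. Suppose instead that $X_n=[W]_{T/n}>0$ for every $n$. Choose $t_n\le T/n$ and $x_n\in\R^3$ with
\[
\sqrt{t_n}\,|W(x_n,t_n)|\ge X_n/2,
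\]
and set $\lambda_n=\sqrt{t_n}$. The fields $W_n=X_n^{-1}W^{x_n,\lambda_n}$ solve \eqref{lin} on $(0,1]$ with $F=0$ and with the flows $(v^i)^{x_n,\lambda_n}$. They satisfy $[W_n]_1\le1$ and $|W_n(0,1)|\ge1/2$.

Lemma \ref{compact} provides a limit $(v^1_\infty,v^2_\infty,W_\infty)$ with $|W_\infty(0,1)|\ge1/2$. By \eqref{sym1}, we may assume that all three fields are invariant in a common direction $e$. The two limit flows have the same initial vorticity. By Lemma \ref{tangent} they coincide, and are either zero or a Lamb-Oseen vortex with axis parallel to $e$. In the first case \eqref{lin} gives $W_\infty=0$ directly, and in the second case Lemma \ref{liouville} does. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\bf Step I: existence and uniqueness.} Existence and \eqref{bounds} are contained in Theorem \ref{exist}. Let $u^1,u^2$ be helical solutions with data $\mu^1,\mu^2$. By that theorem they are global and admissible. By \eqref{mild0}, the difference $w=u^1-u^2$ solves \eqref{lin} with $v^i=u^i$ and $F=H_{\mu^1-\mu^2}$. Lemma \ref{heat} gives
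\begin{equation}\label{Fbound}
\sup_{t>0}\sqrt t\,\|F(t)\|_\infty\le C\|\mu^1-\mu^2\|.
\end{equation}
If $\mu^1=\mu^2$, Proposition \ref{rigid} shows that $w=0$. This proves (1).

The convergence statement in (2) follows. Indeed, the compactness argument in Step IV of the proof of Theorem \ref{exist} applies to the solutions with data $\mu_n$, and every limit point is a helical solution with initial vorticity $\mu$.

\medskip
{\bf Step II: the Lipschitz estimate.} Write $\delta=\|\mu^1-\mu^2\|$. We first claim that
\begin{equation}\label{lipu}
\sup_{t>0}\sqrt t\,\|w(t)\|_\infty\le C(A)\delta .
\end{equation}
If not, there are pairs of data of norm at most $A$ for which $X_n=\sup_{t>0}\sqrt t\,\|w_n(t)\|_\infty$ satisfies $\delta_n/X_n\to0$. Since $X_n\le C(A)$, also $\delta_n\to0$. Choose $(x_n,t_n)$ with $\sqrt{t_n}|w_n(x_n,t_n)|\ge X_n/2$, and let $\lambda_n=\sqrt{t_n}$. Along a subsequence, one of the following holds:
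\begin{enumerate}
\item[(a)] $|\xi(x_n)|/\lambda_n\to\infty$;
\item[(b)] $\lambda_n\to\infty$;
\item[(c)] $t_n$ has a positive finite limit and $x_n'$ is bounded.
\end{enumerate}

In cases (a) and (b), we rescale $(u_n^1,u_n^2,w_n/X_n)$ with parameters $(x_n,\lambda_n)$ and apply Lemma \ref{compact} on $(0,1]$. This is allowed by \eqref{Fbound}. The limit is translation invariant, by \eqref{sym1} or \eqref{sym2}. In case (c), periodicity lets us assume that $x_n$ converges. We then apply Lemma \ref{compact} without rescaling, on an interval containing all the $t_n$, and the limit is helical.

In each case we obtain a nonzero solution of \eqref{lin} with $F=0$, which forms a symmetric triple with the two limit flows. These flows have the same initial vorticity, because $\delta_n\to0$ and the Morrey norm is scale invariant. This contradicts Proposition \ref{rigid} and proves \eqref{lipu}.

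By \eqref{Wder}, we also have $\|\nabla w(t)\|_\infty\le C(A)\delta/t$. Let $D=\sup_{t>0}\|\curl w(t)\|_1$, which is finite by \eqref{bounds}. Then
\begin{align*}
\|(u^1\times\omega^1-u^2\times\omega^2)(s)\|_1&\le\|w\|_\infty\|\omega^1\|_1+\|u^2\|_4\|\curl w\|_1^{3/4}\|\curl w\|_\infty^{1/4}\\
&\le C(A)\big(\delta+\delta^{1/4}D^{3/4}\big)s^{-1/2}.
\end{align*}
Formula \eqref{vmild} gives $D\le C(A)(\delta+\delta^{1/4}D^{3/4})$, and so $D\le C(A)\delta$. This completes the proof of (2).

\medskip
{\bf Step III: large times.} For fixed $\ell>0$ and $t>\ell$, we restart \eqref{vmild} at time $t-\ell$. Lemma \ref{heat} and \eqref{bounds} give
\[
\|\tilde\omega(t)\|_1\le C(A)\big(e^{-\ell}+\ell^{1/2}(t-\ell)^{-1/2}\big).
\]
Letting $t\to\infty$ and then $\ell\to\infty$, we see that $\|\tilde\omega(t)\|_1\to0$.

The fields $\bar u$ and $\bar\omega$ are columnar, so $\bar u\times\bar\omega$ has the form $f(r)e_r$ and its curl vanishes. Taking the vertical mean in \eqref{vmild}, we obtain
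\[
\bar\omega(t)=e^{(t-1)\Delta}\bar\omega(1)+\int_1^t\curl e^{(t-s)\Delta}\,\overline{\tilde u\times\tilde\omega}\,(s)\,ds .
\]
By \eqref{hls} and \eqref{bounds}, $\|\tilde u\times\tilde\omega\|_1\le C\|\omega\|_\infty\|\omega\|_1\le C(A)/s$. Hence the integral is $O(t^{-1/2}\log t)$ in $L^1$.

Again by \eqref{vmild}, we have $\int_{\R^2}\bar\omega(1)\,dx'=\mu(\D)/2\pi$. This vector is invariant under all the rotations $R_\theta$, so it equals $\alpha e_3$. The classical $L^1$ asymptotics of the planar heat equation now give \eqref{asym} for $p=1$. The case $p=\infty$ follows from the planar inequality $\|f\|_\infty\le C\|f\|_1^{1/3}\|\nabla f\|_\infty^{2/3}$ and from $\|\nabla\omega(t)\|_\infty\le C(A)t^{-3/2}$. Interpolation gives the other exponents.
\end{proof}

We have shown that the Cauchy problem for helical flows with measure vorticity has the same properties as the planar one, in spite of vortex stretching. The decomposition into swirl and swirl-free parts makes the stretching harmless at small scales, and the vertical Poincar\'e inequality makes it harmless at large scales.

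Two questions are not answered here. The constant in \eqref{lip} comes from a compactness argument, and we do not know how it grows with $A$. Furthermore, uniqueness is proved among helical solutions only. We do not know whether a large helical measure can also generate a solution which breaks the symmetry; see \cite{GS,BG} for the corresponding question about circular and straight filaments.

\end{document}
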